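\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{conje}{Conjecture}
\newcommand{\nF}{\mathrm{Nrd}_F}
\newcommand{\nE}{\mathrm{Nrd}_E}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\JL}{\mathrm{JL}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\sg}{\operatorname{sg}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\tmu}{\tilde{\mu}}
\newcommand{\tom}{\tilde{\omega}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\bom}{\boldsymbol{\omega}}
\newcommand{\bpsi}{\boldsymbol{\psi}}

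\title{Distinction of discrete series and the conjecture of Prasad and Takloo-Bighash}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The conjecture of Prasad and Takloo-Bighash is established for every twisting character, every inner form of $GL(2n)$ and every non-archimedean local field. We also obtain multiplicity one, and we classify the distinguished generic representations.
\end{abstract}

\section*{Introduction}

Fix a separable quadratic extension $E/F$ of non-archimedean local fields, of any characteristic, and write $\omega_{E/F}$ for its quadratic character. Fix also a central division $F$-algebra $D$ of degree $d$ and an integer $m\geq1$ for which $N=md$ is even, say $N=2n$. The field $E$ embeds in $A=\mathcal M_m(D)$, uniquely up to conjugacy. Put $G=GL(m,D)$ and let $H$ be the centralizer of $E$ in $G$. These groups have reduced norms $\nF:G\to F^\times$ and $\nE:H\to E^\times$.

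Given a character $\mu$ of $E^\times$, put $\tmu=\mu\circ\nE$ and $\omega=\mu_{|F^\times}$. We call a smooth representation $\pi$ of $G$ \emph{distinguished} if $\Hom_H(\pi,\tmu)\neq0$. We call a Langlands parameter \emph{$\omega$-symplectic} (resp.\ \emph{$\omega$-orthogonal}) if it preserves a nondegenerate alternating (resp.\ symmetric) form with similitude factor $\omega$.

\begin{conje}[\cite{PTB}, Conjecture 1]
Let $\pi$ be an irreducible representation of $G$ with Langlands parameter $\phi$. If $\pi$ is distinguished, then
\begin{enumerate}
\item $\phi$ is $\omega$-symplectic;
\item $\epsilon(\frac12,\phi\otimes\Ind_E^F(\mu^{-1}))=(-1)^m\,\omega_{E/F}(-1)^n\mu(-1)^n$.
\end{enumerate}
Conversely, a discrete series representation satisfying 1 and 2 is distinguished.
\end{conje}

In \cite{PTB} the transfer of $\pi$ to $GL(N,F)$ is assumed to be generic, which we shall not need. We prove the following two theorems.

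\begin{theoA}
The conjecture holds for all $E/F$, $D$, $m$ and $\mu$.
\end{theoA}

\begin{theoB}
Let $\pi$ be an irreducible representation of $G$ with parameter $\phi$. Then $\Hom_H(\pi,\tmu)$ has dimension at most one. If it is nonzero, then $\phi$ is $\omega$-symplectic, and every irreducible $\omega$-symplectic parameter $\phi'$ occurring in $\phi$ with odd multiplicity satisfies
$$\epsilon(\tfrac12,\phi'\otimes\Ind_E^F(\mu^{-1}))=(-1)^{2n'/d}\,\omega_{E/F}(-1)^{n'}\mu(-1)^{n'},\qquad 2n'=\dim\phi'.$$
These conditions are also sufficient when $\pi$ is parabolically induced from a discrete series representation, in particular when $\pi$ is tempered or has generic transfer.
\end{theoB}

For $N=2$ the conjecture is the theorem of Tunnell and Saito \cite{Tun,Sai}. For $\mu=1$ and $F$ of characteristic zero, it follows from the work of Xue \cite{Xue}, S\'echerre \cite{Sec}, Suzuki \cite{Suz}, Suzuki and Xue \cite{SX} and Matringe \cite{M25}, the last of whom removed the restriction on the residual characteristic. For general $\mu$, Chommaux \cite{Cho} proved it for Steinberg representations, and Chommaux and Matringe \cite{CM} for level zero cuspidal representations of $GL(N,F)$ in odd residual characteristic. For quaternion algebras in characteristic zero, Xue and Yan \cite{XY} proved the direct implication, and the converse when $\omega=1$ and the base change to $E$ is cuspidal. Multiplicity one is due to Guo \cite{Guo} and to Broussous and Matringe \cite{BM} for $\mu=1$, and to Lu \cite{Lu} for quaternion algebras. For the refined form of the conjecture in Theorem B, see \cite{Suz2}. Unpublished notes of Suzuki on positive characteristic are mentioned in \cite{M25}; we have not seen them. The archimedean case was settled by Suzuki and Tamori \cite{ST}.

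Our starting point is an idea of Matringe \cite{M25}. Distinction of $\pi$ is detected by a pole of an open intertwining period on $GL(2m,D)$, and the parity of the order of this pole can be read off from a functional equation. For $\mu=1$ in characteristic zero, the factor in that equation is computed up to a constant in \cite{SX,MOY}, following \cite{M21}. The constant is found in \cite{M25} for symplectic cuspidal $\pi$, using the direct implication of the conjecture and a symplectic globalization. We use neither. We determine the factor up to a \emph{positive} constant, without any self-duality assumption, by comparing $\pi$ globally with the trivial character of a division algebra. The resulting parity formula involves the sign of a bilinear form on $\pi$. We compute this sign with the help of the same formula for the algebra $F\times F$. Both implications then follow together, for all discrete series.

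Section 1 states the results that we quote. Section 2 studies the double cosets $P\backslash G/H$ and $H\backslash G/H$. The functional equation is proved in Section 3 and applied to discrete series in Section 4. Theorems A and B are deduced in Section 5.

\paragraph{Notation}
Representations are smooth and complex, and ``discrete series'' means irreducible and essentially square-integrable. Parabolic induction, written $\times$, and Jacquet modules are normalized; $\ind$ is unnormalized compact induction. The central character of $\pi$ is $\omega_\pi$, and $\delta_L$ is the modulus character of a group $L$. We write $\varpi$ for a uniformizer of $F$ and $q$ for its residual cardinality. We set $\nu=|\nF|$, $\tom=\omega\circ\nF$ and
$$\pi^*=\pi^\vee\otimes\tom,\qquad \phi^*=\phi^\vee\otimes\omega .$$
For meromorphic functions or operators, $\sim$ means equality up to a positive constant factor.

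Where we say so, $E$ may also be the split algebra $F\times F$. In both cases $z\mapsto z^c$ is its nontrivial automorphism over $F$. We write $E=F[\xi]$ and $\delta=\xi-\xi^c\in E^\times$. For a nontrivial character $\psi$ of $F$, we put $\psi_E(x\xi+y)=\psi(x)$ for $x,y\in F$. Thus $\psi_E(z)=\psi(\mathrm{tr}(z/\delta))$ and $\psi_E(z^c)=\psi_E(z)^{-1}$.

Replacing $(\pi,\mu)$ by $(\pi\nu^z,\mu|\cdot|_E^z)$, with $z\in\C$, affects neither theorem. \emph{We therefore assume throughout that $\mu$ has finite order.}

\section{General results}

\subsection{Representations}

The \emph{exponent} of a cuspidal representation $\rho$ is the real number $a$ such that $\rho\nu^{-a}$ is unitary. The exponents of an irreducible representation are those of its cuspidal support. For the following facts, see \cite{DKV,Tad} in characteristic zero and \cite{B02,B04,BHLS} in positive characteristic. Parameters are defined through the Jacquet--Langlands correspondence and \cite{HT,H00,LRS}.

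\begin{prop}\label{reps}
\begin{enumerate}
\item A discrete series $\Delta$ is the unique irreducible subrepresentation of a product $\rho\nu^{a_1}\times\dots\times\rho\nu^{a_t}$, where $\rho$ is cuspidal and $a_i=s_\rho(\frac{t+1}2-i)$ for a positive integer $s_\rho$. Its Jacquet module along a maximal standard parabolic subgroup is either zero or $\Delta'\otimes\Delta''$, where $\Delta'$ and $\Delta''$ are the discrete series attached to the upper and lower parts of this segment. Its parameter $\phi_\Delta$ is irreducible, and has the same semisimplification, as a Weil--Deligne representation, as $\bigoplus_i\phi_\rho|\cdot|^{a_i}$.
\item A product of unitary discrete series is irreducible.
\item Let $b(\Delta)$ be the largest exponent of $\Delta$. If $b(\Delta_1)\geq\dots\geq b(\Delta_t)$, then $\Delta_1\times\dots\times\Delta_t$ has a unique irreducible quotient $\pi$. Each irreducible $\pi$ arises from a unique multiset $\{\Delta_i\}$, and $\phi_\pi=\bigoplus\phi_{\Delta_i}$. The map $\pi\mapsto\phi_\pi$ is injective and commutes with twists and contragredients.
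\end{enumerate}
\end{prop}

We use Mackey theory and the geometric lemma as in \cite{BZ76,BZ77}, and the basic properties of standard intertwining operators as in \cite[IV]{Wal}. We also need the theorem of Gelfand and Kazhdan.

\begin{prop}[\cite{BZ76}, 6.13 and 6.15]\label{GK}
Let a linear algebraic $F$-group act on an $F$-variety, and let $L$ and $\mathcal X$ be their sets of $F$-points. Let $\tau$ be an involutive homeomorphism of $\mathcal X$ which normalizes the action of $L$ and preserves each $L$-orbit. Then every $L$-invariant distribution on $\mathcal X$ is $\tau$-invariant.
\end{prop}

When $m$ is even, let $\mathcal S\subset G$ be the group of matrices $\left(\begin{smallmatrix}g&\\&g\end{smallmatrix}\right)\left(\begin{smallmatrix}1&x\\&1\end{smallmatrix}\right)$ with blocks of size $m/2$, and let $\Theta$ be its character $\tom(g)\psi(\mathrm{Trd}\,x)$. A \emph{Shalika functional} on $\pi$ is a nonzero element of $\Hom_{\mathcal S}(\pi,\Theta)$.

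\begin{prop}\label{BPW}
Suppose that $F$ has characteristic zero and $m$ is even. Let $\pi$ be a unitary discrete series of $G$, with transfer $\pi_0$ to $GL(N,F)$. The spaces $\Hom_{\mathcal S}(\cdot,\Theta)$ of $\pi$ and of $\pi_0$ have the same dimension, which is at most one. If it is one, then $\int_{F^\times\backslash\mathcal S}\varphi(h)\Theta(h)^{-1}dh$ converges absolutely for every matrix coefficient $\varphi$ of $\pi$, and is nonzero for some $\varphi$.
\end{prop}

The equality of dimensions is \cite[Theorem 1.1]{BPW} and the bound is in \cite{CS}. The last assertion is contained in the spectral expansion of \cite[Section 4]{BPW}, applied to a matrix coefficient.

\subsection{Local factors}

Here $E$ may be split, in which case a factor over $E$ is a product of two factors over $F$. Measures are self-dual, so that
\begin{equation}\label{gammadual}
\gamma(s,\phi,\psi)\gamma(1-s,\phi^\vee,\psi^{-1})=1,\qquad\gamma(s,\phi,\psi^{-1})=\det\phi(-1)\,\gamma(s,\phi,\psi).
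\end{equation}
The same relations hold for $\epsilon$. The $\gamma$-factor of a Weil--Deligne representation depends only on its semisimplification. By \cite{BH},
\begin{equation}\label{BH}
\epsilon(\tfrac12,\phi\otimes\phi^\vee,\psi)=\det\phi(-1)^{\dim\phi-1}.
\end{equation}
Let $\phi_E$ be the restriction of $\phi$ to $E$, and put
$$\epsilon_\mu(\phi)=\epsilon(\tfrac12,\phi_E\otimes\mu^{-1},\psi_E).$$

\begin{lem}\label{eps}
One has $\epsilon_\mu(\phi)\epsilon_\mu(\phi^*)=1$. If $E$ is split and $\phi\simeq\phi^*$, then $\epsilon_\mu(\phi)=1$. If $E$ is a field and $\phi$ is $\omega$-symplectic of dimension $2n$, then
$$\epsilon(\tfrac12,\phi\otimes\Ind_E^F(\mu^{-1}),\psi)=\omega_{E/F}(-1)^n\mu(-1)^n\epsilon_\mu(\phi).$$
\end{lem}
\begin{proof}
The pair $(\phi^*_E\otimes\mu^{-1},\psi_E)$ is the $c$-conjugate of $((\phi_E\otimes\mu^{-1})^\vee,\psi_E^{-1})$. This gives the first assertion. It also gives the second, since the two factors over $F$ are then inverse to each other.

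By inductivity, the left side of the last formula equals
$$\omega_{E/F}(-1)^n\epsilon(\tfrac12,\phi_E\otimes\mu^{-1},\psi\circ\mathrm{tr})=\omega_{E/F}(-1)^n\det(\phi_E\otimes\mu^{-1})(\delta)\,\epsilon_\mu(\phi).$$
As $\det\phi=\omega^n$, the determinant is $\mu(\delta^c/\delta)^n=\mu(-1)^n$.
\end{proof}

Given condition 1 of the conjecture, condition 2 therefore reads $\epsilon_\mu(\phi)=(-1)^m$.

\subsection{Global results}

Let $k$ be a global field without real places, with adele ring $\A$, and let $\bpsi$ be a nontrivial character of $\A/k$. By the Grunwald--Wang theorem, characters of finite order prescribed at finitely many places are the components of some Hecke character of finite order.

\begin{prop}[\cite{B08,BR}]\label{JL}
Let $\mathcal A$ be a central division $k$-algebra of degree $N$. Multiplicity one and strong multiplicity one hold for $\mathcal A^\times$. There is an injection $\JL$ from its irreducible automorphic representations to the discrete automorphic representations of $GL(N,\A)$, which is the identity at split places. If $\JL(\Pi)$ is cuspidal and one of $\Pi_v$, $\JL(\Pi)_v$ is a discrete series, then both are, and they have the same parameter. Every cuspidal representation which is a discrete series at all nonsplit places lies in the image.
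\end{prop}

\begin{prop}\label{FE}
Let $\Pi$ be a cuspidal representation of $GL(N,\A)$ with central character of finite order and local parameters $\phi_v$. Let $\bom$ be a Hecke character of finite order, and let $R=(R_v)$ be one of the families $\wedge^2\phi_v\otimes\bom_v^{-1}$, $\Sym^2\phi_v\otimes\bom_v^{-1}$. For a large finite set $S$ of places, $L^S(s,R)$ is meromorphic and
$$L^S(s,R)=\prod_{v\in S}\gamma(s,R_v,\bpsi_v)\cdot L^S(1-s,R^\vee).$$
The same holds over a separable quadratic extension $l$ of $k$, for the restrictions of the $\phi_v$ twisted by a Hecke character of $l$ of finite order, and for any nontrivial character of $\A_l/l$.
\end{prop}

Over number fields, the first statement is \cite[Theorem 3.5]{Sha}, combined with the equality of Shahidi's twisted factors with the Galois ones \cite[Theorem 1.1]{She}. The second follows from the Rankin--Selberg functional equation for $GL(N)\times GL(2)$ and inductivity. Over function fields both follow from \cite{Laf,Lau}.

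\section{Double cosets}

\subsection{The double cosets $P\backslash G/H$}

Here $E$ may be split. Put $D_E=D\otimes_FE$, which is a semisimple algebra. For a $D_E$-module $X$, let $H_X$ be its automorphism group. For a $D$-vector space $Y$, let $G_Y$ be its automorphism group and $Y_E=Y\otimes_FE$. We take $G=G_V$ and $H=H_V$, where $V$ is a $D_E$-module which is free over $E$. We only need maximal parabolic subgroups; compare \cite{Cho}, which treats all parabolic subgroups when $E$ is a field of characteristic not $2$.

Let $W$ be a $D$-subspace of $V$, and let $X=\{w\in W:\xi w\in W\}$ be its largest $E$-stable subspace. The natural surjection $(W/X)_E\to EW/X$ is injective. Indeed, if $w_1+\xi w_2\in X$ with $w_i\in W$, then $w_2\in X$, and hence $w_1\in X$. By semisimplicity there is therefore a decomposition
$$V=X\oplus Y_E\oplus X',\qquad W=X\oplus Y.$$
So there are finitely many $H$-orbits of subspaces of a given dimension, and the orbit of $W$ is determined by the isomorphism class of $X$. The condition $X=0$ is open and the condition $Y=0$ is closed. Put $L_W=H_X\times G_Y\times H_{X'}\subset H$. The restriction of $\tmu$ to $G_Y$ is $\tom$.

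Let $P$ be the stabilizer of $W$ in $G$, and let $\sigma$ be a representation of $G_W\times G_{V/W}$. The restriction to $H$ of the representation parabolically induced from $\sigma$ has a finite filtration indexed by the orbits. The piece attached to $W$ is $I_W=\ind_{P\cap H}^H(\delta_P^{1/2}\sigma)$. Let $\Jac(\sigma)$ be the Jacquet module of $\sigma$ for the flag $X\subset W\subset EW$. It is a representation of $G_X\times G_Y\times G_Y\times G_{X'}$, a group which contains $L_W$ with $G_Y$ embedded diagonally. A subscript $(L,\chi)$ will denote the largest quotient on which $L$ acts by $\chi$.

\begin{prop}\label{orbit}
There is an isomorphism $(I_W)_{H,\tmu}\simeq\Jac(\sigma)_{L_W,\tmu\vartheta_W}$, functorial in $\sigma$. Here $\vartheta_W$ is a positive character, independent of $\sigma$ and $\mu$, which is trivial if $X$ is free over $E$.
\end{prop}
\begin{proof}
We have $P\cap H=L_W\ltimes U$, where $U$ is the unipotent radical of the stabilizer in $H$ of $X\subset EW$. The natural maps
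$$\Hom_{D_E}(Y_E,X)\to\Hom_D(Y,X),\qquad\Hom_{D_E}(X',Y_E)\to\Hom_D(X',Y_E/Y)$$
are injective maps between spaces of equal dimension. Hence $U$ maps onto the unipotent group defining $\Jac$. Frobenius reciprocity gives the isomorphism, with $\vartheta_W=\delta_{P\cap H}\delta_{P'}^{-1/2}$, where $P'$ is the stabilizer in $G$ of $X\subset W\subset EW$.

Suppose that $X$ is free over $E$; then so is $X'$. If $X_1,X_2$ are $D_E$-modules which are free over $E$, then $X_i\otimes_FE\simeq X_i^2$. Thus, under either of $H_{X_1}$ and $H_{X_2}$, the space $\Hom_D(X_1,X_2)$ is a sum of two copies of $\Hom_{D_E}(X_1,X_2)$. Apply this to the three pairs taken from $X,Y_E,X'$. The remaining block $\Hom_D(Y_E/Y,Y)$ of the radical of $P'$ contributes trivially, because $G_Y$ acts on it by conjugation. So $\delta_{P'}=\delta_{P\cap H}^2$ on $L_W$.
\end{proof}

Taking $Y=0$ gives the following.

\begin{cor}\label{closed}
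Let $E$ be a field. If $\sigma_1$ and $\sigma_2$ are distinguished, then $\sigma_1\times\sigma_2$ has a nonzero $(H,\tmu)$-equivariant linear form which factors through restriction to the closed orbit.
\end{cor}

\subsection{The double cosets $H\backslash G/H$}

Here $E$ is a field. We extend to all $\mu$ the Gelfand argument of \cite{Guo,BM}, keeping track of a sign. Write $A=A^+\oplus A^-$, where $A^+$ consists of the $E$-linear endomorphisms of $V$ and $A^-$ of the $E$-antilinear ones. By the Skolem--Noether theorem, $A^-$ contains invertible elements. Over a splitting field, $A^+$ and $A^-$ become the block diagonal and block antidiagonal matrices. Hence
\begin{equation}\label{norms}
\nF(1+x)=\nE(1-x^2),\qquad\nF(x)=(-1)^n\nE(x^2)\qquad(x\in A^-).
\end{equation}

\begin{lem}\label{cosets}
For each $g\in G$ there are $h_1,h_2\in H$ such that
$$g^{-1}=h_1gh_2,\qquad\nE(h_1)\,\nE(h_2)^c\,\nF(g)=(-1)^n.$$
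\end{lem}
\begin{proof}
Since $\nF(h)=\nE(h)\nE(h)^c$ on $H$, the assertion depends only on $HgH$. It is also compatible with direct sums. We first treat two special cases.

(a) Let $g=1+x$ with $x\in A^-$. Then $g^{-1}=(1-x)(1-x^2)^{-1}=\delta g\delta^{-1}(1-x^2)^{-1}$. By \eqref{norms}, we can take $h_1=\delta$ and $h_2=\delta^{-1}(1-x^2)^{-1}$.

(b) Let $g=\iota(1+x)$, where $\iota\in A^-$ is invertible and $x\in A^-$ is nilpotent. Images and inverse images under $x$ of $D_E$-submodules are submodules. So the usual construction of Jordan blocks gives $V=\bigoplus_j\bigoplus_{0\leq i<j}x^iU_j$, where $U_j$ is a submodule killed by $x^j$ on which $x^{j-1}$ is injective. Choose a $D$-linear, $E$-antilinear automorphism $\iota_j$ of $U_j$. The map $x^iu\mapsto(-1)^ix^i\iota_ju$, for $u\in U_j$, is an invertible element of $A^-$ which anticommutes with $x$. After multiplying $g$ on the left by an element of $H$, we may assume that this element is $\iota$. Then $g^2=\iota^2(1-x^2)\in H$, and $\nF(g)=(-1)^n\nE(g^2)$ by \eqref{norms}. Take $h_1=g^{-2}$ and $h_2=1$.

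In general write $g=g^++g^-$ with $g^\pm\in A^\pm$. Put $\xi'=g\xi g^{-1}$, $u=\xi-\xi'$ and $u'=\xi'-\xi^c$. As $\xi$ and $\xi'$ satisfy the same quadratic equation,
$$u'\xi=\xi'u',\quad u'\xi'=\xi u',\quad uu'=-u'u,\quad u^2+u'^2=\delta^2,\quad ug=\delta g^-,\quad u'g=\delta g^+.$$
Write $V=V_1\oplus V_2$, with $u'^2$ invertible on $V_1$ and nilpotent on $V_2$. Both summands are stable under $\xi$ and $\xi'$, so $V_i$ and $g^{-1}V_i$ are $D_E$-modules of the same dimension. Choose $h\in H$ with $hV_i=g^{-1}V_i$ for $i=1,2$. Replacing $g$ by $gh$ does not change $\xi'$, so we may assume that $g$ preserves both summands.

On $V_1$, the element $g^+$ is invertible and we are reduced to (a). On $V_2$, the elements $u$ and $g^-$ are invertible. There $(g^-)^{-1}g^+=g^{-1}u^{-1}u'g$ is nilpotent, because $u$ and $u'$ anticommute, and we are in case (b).
\end{proof}

Let $\pi$ be irreducible with $\pi\simeq\pi^*$. Up to a scalar, there is a unique nonzero bilinear form $B$ on $\pi$ with $B(\pi(g)v,\pi(g)v')=\tom(g)B(v,v')$. We define $c(\pi)\in\{\pm1\}$ by
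\begin{equation}\label{defc}
B(v',v)=\omega(-1)^nc(\pi)B(v,v').
\end{equation}
This sign depends on $\pi$ and $\omega$, but not otherwise on $(E,\mu)$.

\begin{prop}\label{gelfand}
Let $\pi$ be irreducible and distinguished. Suppose that $\pi^*$ is distinguished too, which is automatic if $\pi$ is unitary. Then $\pi\simeq\pi^*$, $\dim\Hom_H(\pi,\tmu)=1$ and $c(\pi)=1$.
\end{prop}
\begin{proof}
If $\pi$ is unitary, complex conjugation shows that $\pi^\vee$ is distinguished for $\mu^{-1}$, hence that $\pi^*$ is distinguished for $\mu\circ c$. Translating the linear form by an invertible element of $A^-$ replaces $\mu\circ c$ by $\mu$.

Take nonzero equivariant forms $\ell$ on $\pi$ and $\ell^*$ on $\pi^*$. For $f\in\mathcal C_c^\infty(G)$, view $\pi(f)$ as an element of $\pi\otimes\pi^\vee$ and put $T(f)=(\ell\otimes\ell^*)(\pi(f))$. The generalized function $T(g)\mu(z)^{-1}$ on $G\times E^\times$ is invariant under
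$$(g,z)\mapsto(h_1gh_2,\ \nE(h_1)\nE(h_2)^cz),\qquad h_1,h_2\in H.$$
The involution $(g,z)\mapsto(g^{-1},(-1)^n\nF(g)^{-1}z)$ normalizes this action and preserves Haar measure. It preserves each orbit by Lemma \ref{cosets}. Proposition \ref{GK} gives $T(g)=\omega(-1)^n\tom(g)T(g^{-1})$, that is,
$$(\ell\otimes\ell^*)(\pi(f))=\omega(-1)^n(\ell^*\otimes\ell)(\pi^*(f)).$$
If $\pi\not\simeq\pi^*$, the operators $\pi(f)$ and $\pi^*(f)$ can be prescribed independently, which is absurd. So we may identify $\pi^*$ with $\pi$ by means of $B$. Choosing $f$ such that $\pi(f)$ is $x\mapsto B(x,v')v$, we get
$$\ell(v)\ell^*(v')=c(\pi)\,\ell^*(v)\ell(v')$$
for all $v,v'$. Thus every $\ell$ is proportional to $\ell^*$, and $c(\pi)=1$.
\end{proof}

\section{The open intertwining period}

In this section $E$ may be split and $N=md$ may be odd.

\subsection{Preliminaries}

Identify $A^2$ with $A\otimes_FE$ by $(x,y)\mapsto x\xi+y$. Right multiplication embeds $H'=(A\otimes_FE)^\times$ in $G'=GL(2,A)=GL(2m,D)$ as the centralizer of $E$. Let $P$ be the upper triangular parabolic subgroup of $G'$ with Levi factor $G\times G$. Then $PH'$ is the open double coset, and $P\cap H'$ is the diagonal copy of $G$. Put $w=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $u(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$.

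For a representation $\pi$ of $G$ of finite length, let $\langle\cdot\rangle:\pi\otimes\pi^*\to\C$ be the natural pairing, and put $I(s,\pi)=\pi\nu^s\times\pi^*\nu^{-s}$. For $f\in I(s,\pi)$ we consider
$$J(s,\pi)f=\int_{G\backslash H'}\langle f(h)\rangle\,\tmu(h)^{-1}dh,\qquad M(s,\pi)f(g)=\int_Af(wu(x)g)^{\mathrm{flip}}dx,$$
where ``flip'' exchanges the two tensor factors. Thus $M(s,\pi):I(s,\pi)\to I(-s,\pi^*)$ is the standard intertwining operator, and $J(s,\pi)$ is an intertwining period in the sense of \cite{JLR}.

For a Schwartz function $\Phi$ on $A^2$ and $\mathrm{Re}(s)$ large, the function
\begin{equation}\label{godement}
f_{\Phi,s}(g)=\nu(g)^{s+N/2}\int_G\Phi((0,a)g)\nu(a)^{2s+N}da
\end{equation}
lies in $\nu^s\times\nu^{-s}$, and
\begin{equation}\label{godement2}
\int_{G\backslash H'}f_{\Phi,s}(h)dh=\int_{H'}\Phi(h)\nu(h)^{s+N/2}dh,
\end{equation}
where the right side converges absolutely.

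Suppose that $\pi$ is irreducible and unitary up to a twist. View $\pi\otimes\pi^*$ as a space of operators of finite rank on a Hilbert space, with the trace norm $\|\cdot\|_1$. For $f\in I(s,\pi)$, the function $\|f\|_1$ is bounded by a multiple of $f_{\Phi,s'}$, where $\Phi\geq0$, $\Phi(0)>0$ and $s'-\mathrm{Re}(s)$ is a real constant. Hence
\begin{equation}\label{conv}
\int_{G\backslash H'}\|f(h)\|_1\,dh<\infty\qquad\text{for }\mathrm{Re}(s)\gg0,
\end{equation}
and in particular $J(s,\pi)$ converges there. On sections supported in $PH'$ it converges, and is nonzero, for every $s$. The next proof is an elementary case of the method of Blanc and Delorme \cite{BD}; see also \cite{ChM}.

\begin{prop}\label{cont}
Let $\pi$ be irreducible and unitary up to a twist. There is a nonzero $Q\in\C[q^{\pm s}]$ such that $Q(s)J(s,\pi)$ is polynomial in $q^{\pm s}$. There is a nonzero rational function $\alpha(s,\pi)$ of $q^{-s}$ such that
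\begin{equation}\label{feq}
J(-s,\pi^*)\circ M(s,\pi)=\alpha(s,\pi)J(s,\pi).
\end{equation}
\end{prop}
\begin{proof}
Let $\mathcal I$ be the $\C[q^{\pm s}]$-module of polynomial sections of $I(s,\pi)$, and let $\mathcal I^\circ$ consist of those supported in $PH'$. Consider a non-open orbit, so that $X\neq0$. Let $z\in L_W$ act by $\varpi$ on $X$ and trivially on $Y_E\oplus X'$. It acts on $\Jac(\pi\nu^s\otimes\pi^*\nu^{-s})$ by $q^{-sd\dim X}z_0$, where $z_0$ comes from its central action on a Jacquet module of $\pi$. That module has finite length, so $z_0$ has a minimal polynomial $p_W$. By Proposition \ref{orbit}, the coinvariants of the corresponding piece of $\mathcal I$ are killed by
$$Q_W(s)=p_W\big(\tmu(z)\vartheta_W(z)q^{sd\dim X}\big).$$
So $Q=\prod Q_W$, the product being over the non-open orbits, kills $(\mathcal I/\mathcal I^\circ)_{H',\tmu}$. For $f\in\mathcal I$ it follows that $Q(s)J(s,\pi)f=J(s,\pi)f^\circ$ for some $f^\circ\in\mathcal I^\circ$, and the right side is polynomial.

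If $Q(s)\neq0$, only the open orbit contributes to $\Hom_{H'}(I(s,\pi),\tmu)$. Its contribution is $\Hom_G(\pi\otimes\pi^*,\tom)$, which has dimension one. This gives \eqref{feq}, and $\alpha\neq0$ because $M(s,\pi)$ is generically invertible.
\end{proof}

Let $e(\pi,\mu)\geq0$ be the order of the pole of $J(s,\pi)$ at $s=0$. The leading coefficient of $J(s,\pi)$ there is a nonzero element of $\Hom_{H'}(\pi\times\pi^*,\tmu)$. For cuspidal $\pi$ and $\mu=1$, the first part of the next proposition is in \cite{MOY}.

\begin{prop}\label{pole}
Let $\pi$ be a unitary discrete series, with $N$ even.
\begin{enumerate}
\item If $E$ is a field, then $e(\pi,\mu)=1$ if $\pi$ is distinguished, and $e(\pi,\mu)=0$ otherwise.
\item Let $E=F\times F$ and $\mu=(\chi,\omega\chi^{-1})$, with $\omega$ fixed and $\chi$ unramified of finite order. For all but finitely many $\chi$, if $e(\pi,\mu)>0$ then $m$ is even and $\pi$ has a Shalika functional.
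\end{enumerate}
\end{prop}
\begin{proof}
If $e(\pi,\mu)>0$, the leading coefficient vanishes on sections supported in $PH'$. So some non-open orbit has nonzero coinvariants at $s=0$, and $Q_W(0)=0$ for that orbit. Now suppose that $X$ is free over $E$ and $0\neq X\neq W$. Then $|\tmu(z)\vartheta_W(z)|=1$, while by Casselman's criterion no root of $p_W$ has absolute value one. So $Q_W(0)\neq0$ for such orbits.

1. Only the closed orbit $X=W$ remains. For it $p_W$ has degree one, so $e(\pi,\mu)\leq1$. If this orbit contributes, $\pi$ is distinguished. Conversely, if $\pi$ is distinguished, so is $\pi^*$. Corollary \ref{closed} then gives a nonzero equivariant form on $\pi\times\pi^*$ which vanishes on sections supported in $PH'$. As $\pi\times\pi^*$ is irreducible and unitary, every equivariant form is a multiple of this one, by Proposition \ref{gelfand}. So $J(s,\pi)$ cannot be regular at $0$.

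2. Let $a$ and $b$ be the $D$-dimensions of the two components of $X$. Then $\tmu(z)=\chi(\varpi)^{d(a-b)}\omega(\varpi)^{db}$. After excluding finitely many $\chi$, we have $Q_W(0)\neq0$ whenever $a\neq b$. So if $e(\pi,\mu)>0$, the orbit with $X=W$ and $a=b$ contributes. Thus $m=2a$, and $\pi$ has a nonzero linear form on which $L=GL(a,D)\times GL(a,D)$ acts by $\tmu$.

Let $U\simeq\mathcal M_a(D)$ be the radical of the standard parabolic subgroup with Levi factor $L$. The $L$-orbits of characters of $U$ are represented by $\theta_0,\dots,\theta_a$, where $\theta_i$ is $\psi\circ\mathrm{Trd}$ applied to the lower left $i\times i$ block. Let $L_i$ be the stabilizer of $\theta_i$. The restriction of $\pi$ to $LU$ is filtered by the representations $\ind_{L_iU}^{LU}(\pi_{U,\theta_i})$. So for some $i$ there is a nonzero form on $\pi$ transforming by $\theta_i$ under $U$ and by $\tmu\delta_{L_i}$ under $L_i$.

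If $i=a$, this form is a Shalika functional. If $i<a$, it factors through the Jacquet module of type $(a-i,a+i)$. The element $\diag(\varpi I_{a-i},I_{a+i})\in L_i$ acts on it by $\chi(\varpi)^{d(a-i)}$ times a constant independent of $\chi$. This can happen for only finitely many $\chi$.
\end{proof}

Our aim is now to compare $\alpha(s,\pi)$ with
$$\Gamma(s,\phi)=\det\phi(-1)\,\frac{\gamma(s+\frac12,\phi_E\otimes\mu^{-1},\psi_E)\ \gamma(2s+1,\wedge^2\phi\otimes\omega^{-1},\psi)}{\gamma(2s,\Sym^2\phi\otimes\omega^{-1},\psi)}.$$
Put also
$$\beta(s,\phi_1,\phi_2)=\frac{\gamma(2s+1,\phi_1\otimes\phi_2\otimes\omega^{-1},\psi)}{\gamma(2s,\phi_1\otimes\phi_2\otimes\omega^{-1},\psi)}.$$
Then
\begin{equation}\label{Gamma}
\Gamma(s,\phi_1\oplus\phi_2)=\Gamma(s,\phi_1)\Gamma(s,\phi_2)\beta(s,\phi_1,\phi_2),\qquad\Gamma(s,\phi)\Gamma(-s,\phi^*)=\beta(s,\phi,\phi).
\end{equation}
The first identity is clear. In the second, the factors over $E$ cancel as in Lemma \ref{eps}. The rest follows from \eqref{gammadual}, since $\det(\phi\oplus\phi^*)$ and $\det(\phi\otimes\phi\otimes\omega^{-1})$ both take the value $\omega(-1)^{\dim\phi}$ at $-1$.

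For irreducible $\rho_1,\rho_2$, let $\lambda(s,\rho_1,\rho_2)$ be the scalar by which the composite of the two opposite standard intertwining operators acts on $\rho_1\nu^s\times\rho_2^*\nu^{-s}$. Applying \eqref{feq} twice gives
\begin{equation}\label{lambda}
\lambda(s,\rho,\rho)\sim\alpha(s,\rho)\alpha(-s,\rho^*).
\end{equation}

\subsection{Two computations in rank one}

In Lemma \ref{GL2} and in Section \ref{secmult} we also allow $F=\C$. In that case we use sections finite under the unitary group of $\C^N\otimes\C^2$, where the two eigenlines of $E$ in $\C^2$ are orthogonal. This group meets $H'$ in a maximal compact subgroup.

\begin{lem}\label{GL2}
Let $N=1$. For characters $\chi,\chi'$ of $F^\times$, the period $J(s,\chi)$ is meromorphic and satisfies \eqref{feq}, with $\alpha(s,\chi)\sim\Gamma(s,\chi)$. Moreover $\lambda(s,\chi,\chi')\sim\beta(s,\chi,\chi')$.
\end{lem}
\begin{proof}
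Flat sections of $\chi_1\times\chi_2$ are combinations, with meromorphic coefficients, of the sections
$$f_\Phi^{\chi_1,\chi_2}(g)=\chi_1(\det g)|\det g|^{1/2}\int_{F^\times}\Phi((0,a)g)\,\chi_1\chi_2^{-1}(a)\,|a|\,d^\times a.$$
Put $\Phi^\sharp(x,y)=\int\Phi(x',y')\psi(x'y-y'x)dx'dy'$. The standard operator $M$ satisfies
$$Mf^{\chi_1,\chi_2}_\Phi(1)=\chi_1(-1)\iint\Phi(a,x)\,\chi_1\chi_2^{-1}(a)\,dx\,d^\times a.$$
By Tate's functional equation in the variable $a$, and by equivariance,
\begin{equation}\label{Mf}
Mf_\Phi^{\chi_1,\chi_2}=\chi_1(-1)\gamma(0,\chi_1\chi_2^{-1},\psi)^{-1}f_{\Phi^\sharp}^{\chi_2,\chi_1}.
\end{equation}
As $\Phi^{\sharp\sharp}=\Phi$, this and \eqref{gammadual} give the formula for $\lambda$.

Now take $\chi_1=\chi|\cdot|^s$ and $\chi_2=\chi^{-1}\omega|\cdot|^{-s}$. In terms of Tate integrals over $E$,
$$J(s,\chi)f_\Phi^{\chi_1,\chi_2}=Z(s+\tfrac12,\Phi,\chi_E\mu^{-1}),\qquad J(-s,\chi^*)f_{\Phi^\sharp}^{\chi_2,\chi_1}=Z(\tfrac12-s,\Phi^\sharp,\chi_E^{-1}(\mu\circ c)).$$
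For $z=x\xi+y$ and $z'=x'\xi+y'$, we have $\psi(x'y-y'x)=\psi_E(z'z^c)$. So $\Phi^\sharp\circ c$ is the Fourier transform of $\Phi$ with respect to $\psi_E$. The second Tate integral is therefore $\gamma(s+\frac12,\chi_E\mu^{-1},\psi_E)$ times the first. With \eqref{Mf}, this proves the lemma.
\end{proof}

The next computation is the source of the sign $(-1)^m$ in the conjecture.

\begin{lem}\label{division}
Suppose that $m=1$, $E$ is split, $\mathcal O_E=\mathcal O_F[\xi]$, $\mu=1$ and $\psi$ has conductor $\mathcal O_F$. Let $\phi$ be the parameter of the trivial character $\mathbf 1$ of $D^\times$. Then $\alpha(s,\mathbf 1)\sim(-1)^{N-1}\Gamma(s,\phi)$.
\end{lem}
\begin{proof}
Put $\zeta(s)=(1-q^{-s})^{-1}$. Let $f_s$ be the section \eqref{godement} attached to the characteristic function of $\mathcal O_D^2=\mathcal O_D\otimes\mathcal O_E$. It is fixed by $GL(2,\mathcal O_D)$. We have $f_s(1)\sim\zeta(2s+N)$ and $M(s,\mathbf 1)f_s(1)\sim\zeta(2s)$, and \eqref{godement2} gives $J(s,\mathbf 1)f_s\sim\zeta(s+N/2)^2$. Hence
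$$\alpha(s,\mathbf 1)\sim\frac{\zeta(2s)\,\zeta(N/2-s)^2}{\zeta(N-2s)\,\zeta(N/2+s)^2}.$$

The semisimplification of $\phi$ is $\bigoplus_{i=1}^N|\cdot|^{a_i}$ with $a_i=\frac{N+1}2-i$. Write $\gamma(s)=\zeta(1-s)/\zeta(s)$. Since $\zeta(-s)=-q^{-s}\zeta(s)$, we have $\gamma(s)\sim-q^{-s}\zeta(s-1)/\zeta(s)$. As $1+a_j=a_{j-1}$, the exterior square factor cancels all terms of the symmetric square factor except those indexed by the pairs $(i,N)$. Thus
$$\Gamma(s,\phi)=\prod_{i=1}^N\frac{\gamma(s+\frac12+a_i)^2}{\gamma(2s+1-i)}\sim(-1)^N\frac{\zeta(2s)\,\zeta(s-N/2)^2}{\zeta(2s-N)\,\zeta(s+N/2)^2}.$$
Finally $\zeta(s-N/2)^2/\zeta(2s-N)=-\zeta(N/2-s)^2/\zeta(N-2s)$.
\end{proof}

\subsection{Multiplicativity}\label{secmult}

The following argument is modelled on \cite{M21,SX}.

\begin{prop}\label{mult}
Let $\rho_1,\dots,\rho_t$ be cuspidal representations (characters if $F=\C$), and let $\pi$ be an irreducible unitary subrepresentation of $\tilde\pi=\rho_1\times\dots\times\rho_t$. Then $J(s,\pi)$ is meromorphic and satisfies \eqref{feq}, with
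$$\alpha(s,\pi)\sim\prod_i\alpha(s,\rho_i)\prod_{i<j}\lambda(s,\rho_i,\rho_j).$$
\end{prop}
\begin{proof}
Sections of $I(s,\pi)$ lift to sections of $\pi\nu^s\times\tilde\pi^*\nu^{-s}\subset I(s,\tilde\pi)$, compatibly with $J$ and $M$. So it is enough to treat $\tilde\pi$. Let $R=LU$ be the parabolic subgroup from which it is induced. Then $\tilde\pi^*=\rho_1^*\times\dots\times\rho_t^*$, and the pairing is given by integration over $R\backslash G$.

Label the $2t$ diagonal blocks of $G'$ by $1,\dots,t,1',\dots,t'$. Let block $i$ carry $\rho_i\nu^s$ and block $i'$ carry $\rho_i^*\nu^{-s}$. Each ordering $a$ of the labels defines a parabolic subgroup, with radical $U_a$, and an induced representation $I_a$. Let $M_{b|a}:I_a\to I_b$ be the operator given by integration over $(U_a\cap U_b)\backslash U_b$. We use the orderings
$$a=(1,\dots,t,1',\dots,t'),\qquad b=(1,1',2,2',\dots,t,t'),$$
and the orderings $a',b'$ obtained from them by exchanging each $i$ with $i'$. The operators below only move primed labels past unprimed ones, so they are well defined and meromorphic in $s$.

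We have $I_a=I(s,\tilde\pi)$. The representation $I_b$ is induced from $\bigotimes_iI(s,\rho_i)$ through a parabolic subgroup $R'=L'U'$. The intersection $R'\cap H'$ is the parabolic subgroup $R_E=L_EU_E$ of $H'$ obtained from $R$ by extension of scalars, and $\delta_{R'}^{1/2}=\delta_{R_E}$ on it. So we can define a meromorphic family of forms on $I_b$ by the compact integration
$$\mathcal J(s)f=\int_{R_E\backslash H'}\Big(\bigotimes_iJ(s,\rho_i)\Big)(f(h))\,\tmu(h)^{-1}dh.$$
For $f\in I_a$, combining the integrations over $R\backslash G$ and $G\backslash H'$ gives
$$J(s,\tilde\pi)f=\int_{R_E\backslash H'}\int_{L\backslash L_E}\int_{U\backslash U_E}\langle f(ulh)\rangle\,\tmu(lh)^{-1}\delta_{R_E}(l)^{-1}du\,dl\,dh.$$
For $i<j$, if the $(i,j)$ block of an element of $U_E$ is $x\xi+y$, then its $(i',j)$ block in $G'$ is $x$. Filtering by $j-i$, we see that $U\backslash U_E$ maps isomorphically onto $(U'\cap P)\backslash U'=(U_a\cap U_b)\backslash U_b$, and that invariant measures correspond. Therefore
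\begin{equation}\label{JM}
J(s,\tilde\pi)\sim\mathcal J(s)\circ M_{b|a}.
\end{equation}
These steps are justified for $\mathrm{Re}(s)\gg0$ by replacing $\langle f\rangle$ with $\|f\|_1$. The inner integral then becomes a convergent intertwining integral for real characters, and the middle one converges by \eqref{conv}.

Write $w$ for left translation by $w$ followed by the flip. Then $M(s,\tilde\pi)=wM_{a'|a}$, and $M_{b|a}w=wM_{b'|a'}$. In the chain $a,b,b',a'$ no pair of labels is exchanged twice, so $M_{a'|a}\sim M_{a'|b'}M_{b'|b}M_{b|a}$. The orderings $a'$ and $b'$ differ on the pairs $(i,j')$ with $i<j$, so $M_{b'|a'}M_{a'|b'}\sim\prod_{i<j}\lambda(s,\rho_i,\rho_j)$. Let $\mathcal J^*$ be the analogue of $\mathcal J$ for the $\rho_i^*$. Applying \eqref{JM} to $\tilde\pi^*$, we obtain
$$J(-s,\tilde\pi^*)M(s,\tilde\pi)\sim\prod_{i<j}\lambda(s,\rho_i,\rho_j)\cdot\mathcal J^*(-s)\,wM_{b'|b}\,M_{b|a}.$$
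The operator $wM_{b'|b}$ is induced from $\bigotimes_iM(s,\rho_i)$. Hence $\mathcal J^*(-s)wM_{b'|b}\sim\prod_i\alpha(s,\rho_i)\,\mathcal J(s)$, and \eqref{JM} finishes the proof.
\end{proof}

\begin{cor}\label{principal}
Let $D=F$ and let $\pi$ be an irreducible unitary subrepresentation of a principal series, with parameter $\phi$. Then $\alpha(s,\pi)\sim\Gamma(s,\phi)$.

Suppose moreover that $\pi$ is generic, that $\pi$, $E/F$ and $\mu$ are unramified, and that $\mathcal O_E=\mathcal O_F[\xi]$. Let $f_s$ be the spherical section with $\langle f_s(1)\rangle=1$, and give volume one to the groups of integral points. Then
\begin{equation}\label{unram}
J(s,\pi)f_s=\frac{L(s+\frac12,\phi_E\otimes\mu^{-1})\,L(2s,\wedge^2\phi\otimes\omega^{-1})}{L(2s+1,\Sym^2\phi\otimes\omega^{-1})}.
\end{equation}
\end{cor}
\begin{proof}
The first assertion follows from Lemma \ref{GL2}, Proposition \ref{mult} and \eqref{Gamma}. For the second, write $\pi=\chi_1\times\dots\times\chi_N$. With the stated measures, \eqref{JM} is an equality. By the Gindikin--Karpelevich formula, $M_{b|a}$ contributes $\prod_{i<j}L(2s,\chi_i\chi_j\omega^{-1})/L(2s+1,\chi_i\chi_j\omega^{-1})$. By the proof of Lemma \ref{GL2}, $\mathcal J(s)$ contributes $\prod_iL(s+\frac12,\chi_{i,E}\mu^{-1})/L(2s+1,\chi_i^2\omega^{-1})$.
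\end{proof}

\subsection{The functional equation for discrete series}

Choose a global field $k$ without real places and a place $v_0$ with $k_{v_0}=F$. Choose a separable quadratic field extension $l=k[\xi]$ with $l\otimes_kF=E$, and a nontrivial character $\bpsi$ of $\A/k$. From now on we use this $\xi$ as generator of $E$, and we take $\psi=\bpsi_{v_0}$. These choices depend only on $E/F$.

\begin{thm}\label{factor}
If $\pi$ is a discrete series of $GL(m,D)$ with central character of finite order, then
$$\alpha(s,\pi)\sim(-1)^{N-m}\,\Gamma(s,\phi_\pi).$$
\end{thm}
\begin{proof}
\emph{Step 1: reduction to cuspidal $\pi$.} Embed $\pi$ in $\rho\nu^{a_1}\times\dots\times\rho\nu^{a_t}$ as in Proposition \ref{reps}. Then $\omega_\rho$ has finite order. We have
$$\alpha(s,\rho\nu^{a})=\alpha(s+a,\rho),\qquad\lambda(s,\rho\nu^a,\rho\nu^b)=\lambda(s+\tfrac{a+b}2,\rho,\rho),$$
and the same relations hold for $\Gamma$ and $\beta$. If the theorem holds for $\rho$ and $\rho^*$, then $\lambda(s,\rho,\rho)\sim\beta(s,\phi_\rho,\phi_\rho)$ by \eqref{Gamma} and \eqref{lambda}. The theorem for $\pi$ then follows from Proposition \ref{mult} and \eqref{Gamma}. So we assume that $\pi$ is cuspidal. By Lemma \ref{GL2} we may also assume $N\geq2$.

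\smallskip
\emph{Step 2: the global groups.} Let $r\in\{1,\dots,N\}$ be such that $A$ has Hasse invariant $-r/N$. Then $m=\gcd(r,N)$, so that
\begin{equation}\label{parityr}
(N-1)r\equiv N-m\pmod2.
\end{equation}
Choose finite places $v_1,\dots,v_r\neq v_0$ which split in $l$, at which $\xi$ generates the maximal order and $\bpsi$ is unramified. Let $\mathcal A$ be the central simple $k$-algebra of degree $N$ with invariant $-r/N$ at $v_0$, invariant $1/N$ at $v_1,\dots,v_r$, and invariant $0$ elsewhere. Both $\mathcal A$ and $\mathcal A\otimes_kl$ are division algebras, as one sees at $v_1$. Define $k$-groups $\mathbf G,\mathbf G',\mathbf H',\mathbf P$ from $\mathcal A$ and $l$ as in the local case.

Let $\bmu$ be a Hecke character of $l$ of finite order, equal to $\mu$ above $v_0$ and trivial above $v_1,\dots,v_r$. Let $\bom$ be its restriction to $\A^\times$. Let $\bom_0$ be a Hecke character of $k$ of finite order, equal to $\omega_\pi$ at $v_0$ and trivial at $v_1,\dots,v_r$.

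\smallskip
\emph{Step 3: globalization of $\pi$.} We use a Poincar\'e series, as in \cite[Appendice 1]{H84} and \cite{GL}. For each place $v$ we choose a smooth function $\varphi_v$ on $\mathbf G(k_v)$, compactly supported modulo the center, with central character $\bom_{0,v}$ and with $\varphi_v(1)=1$.
\begin{itemize}
\item At $v_0$ it is a matrix coefficient of $\pi$. At $v_1,\dots,v_r$ it is constant. At complex places it is arbitrary.
\item At any other place, it generates under right translation a representation in a Bernstein block attached to the diagonal torus. At one such place $v_*$, the $N$ characters defining the block have pairwise distinct restrictions to the units. To obtain such functions, project a suitable function to the block and translate it on the left.
\item At almost all places, it is right invariant under $K_v=GL(N,\mathcal O_v)$ and supported in $k_v^\times K_v$.
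\end{itemize}
Only finitely many $x\in\mathbf G(k)/k^\times$ lie in the support of $\varphi=\bigotimes\varphi_v$. If such an $x$ is not central, then for almost all $v$ it lies in $K_v$ and has nonscalar reduction. It then lies outside $k_v^\times I_v$ for some Iwahori subgroup $I_v\subset K_v$. Choose a different such place for each noncentral $x$, and cut the support of $\varphi_v$ down to $k_v^\times I_v$. The second condition above still holds.

Now $\sum_{x\in\mathbf G(k)/k^\times}\varphi(xg)$ equals $1$ at $g=1$. Since $\A^\times\mathbf G(k)\backslash\mathbf G(\A)$ is compact, this function has nonzero projection to some irreducible automorphic representation $\Pi$. We have $\Pi_{v_0}=\pi$ and $\Pi_{v_i}=\mathbf 1$ for $1\leq i\leq r$, and every other component embeds in a principal series. By \cite{MW89}, the cuspidal support of a local component of a residual representation has repeated inertial classes. The condition at $v_*$ therefore forces $\JL(\Pi)$ to be cuspidal. By Proposition \ref{JL}, $\Pi_v$ and $\JL(\Pi)_v$ have the same parameter $\phi_v$ for every $v$.

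\smallskip
\emph{Step 4: the product formula.} Realize $\Pi^*$ as the complex conjugate of $\Pi$, multiplied by $\bom\circ\mathrm{Nrd}$. The Petersson pairing between $\Pi$ and $\Pi^*$ is a product of local pairings. Let $\mathcal E(f_s)$ be the Eisenstein series on $\mathbf G'(\A)$ attached to a factorizable section $f_s$ of $\Pi\nu^s\times\Pi^*\nu^{-s}$.

Because $\mathcal A\otimes_kl$ is a division algebra, we have $\mathbf G'(k)=\mathbf P(k)\mathbf H'(k)$, and $\A^\times\mathbf H'(k)\backslash\mathbf H'(\A)$ is compact. For $\mathrm{Re}(s)\gg0$, unfolding gives
$$\int_{\A^\times\mathbf H'(k)\backslash\mathbf H'(\A)}\mathcal E(f_s)(h)\,\tilde{\bmu}(h)^{-1}dh=\prod_vJ(s,\Pi_v)f_{s,v}.$$
The same holds for $\Pi^*$. By \eqref{unram} and Proposition \ref{FE}, both identities continue meromorphically.

Let $S$ be a large finite set of places, outside of which $f_s$ is spherical. Write $\Omega$, $\Lambda$, $\Sigma$ for the families $(\phi_v)_{l_v}\otimes\bmu_v^{-1}$, $\wedge^2\phi_v\otimes\bom_v^{-1}$, $\Sym^2\phi_v\otimes\bom_v^{-1}$. Outside $S$, the operator $M(s)$ multiplies the spherical section by $L^S(2s,\Lambda\oplus\Sigma)/L^S(2s+1,\Lambda\oplus\Sigma)$. The equation $\mathcal E(f_s)=\mathcal E(M(s)f_s)$ of \cite[IV.1]{MW95} and formula \eqref{unram} now give
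$$\prod_{v\in S}\alpha(s,\Pi_v)\sim\frac{L^S(s+\frac12,\Omega)}{L^S(\frac12-s,\Omega^\vee)}\cdot\frac{L^S(2s+1,\Lambda)}{L^S(-2s,\Lambda^\vee)}\cdot\frac{L^S(1-2s,\Sigma^\vee)}{L^S(2s,\Sigma)}.$$
Apply Proposition \ref{FE}, using the character $x\xi+y\mapsto\bpsi(x)$ of $\A_l/l$. As $\prod_{v\in S}\det\phi_v(-1)=1$, the right side equals $\prod_{v\in S}\Gamma(s,\phi_v)$.

The places other than $v_0,\dots,v_r$ cancel by Corollary \ref{principal}. Lemma \ref{division} then gives $\alpha(s,\pi)\sim(-1)^{(N-1)r}\Gamma(s,\phi_\pi)$, and we conclude by \eqref{parityr}.
\end{proof}

\section{Distinguished discrete series}

We return to the case $N=2n$. In the next two subsections $\pi$ is a discrete series with $\pi\simeq\pi^*$, and $\phi$ is its parameter. Since $\omega_\pi^2=\omega^N$, the central character has finite order and $\pi$ is unitary. Being irreducible, $\phi$ is either $\omega$-symplectic or $\omega$-orthogonal, and not both. We put $\kappa(\phi)=1$ in the first case and $\kappa(\phi)=-1$ in the second.

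\subsection{A parity formula}

\begin{prop}\label{parity}
Whether $E$ is a field or is split,
$$(-1)^{e(\pi,\mu)}c(\pi)=(-1)^{m+1}\kappa(\phi)\,\epsilon_\mu(\phi).$$
\end{prop}
\begin{proof}
For a nonzero meromorphic function with leading Laurent coefficient $a$ at $s=0$, let $\sg$ denote $a/|a|$. We compute $\sg$ on both sides of Theorem \ref{factor}.

Identify $\pi^*$ with $\pi$ by means of $B$, so that $I(s,\pi)=\pi\nu^s\times\pi\nu^{-s}$. The period $J(s,\pi^*)$ is defined by the transpose of $B$. So \eqref{defc} and \eqref{feq} give
\begin{equation}\label{feq2}
\omega(-1)^nc(\pi)\,J(-s,\pi)M(s,\pi)=\alpha(s,\pi)J(s,\pi).
\end{equation}
As $\pi\times\pi$ is irreducible, the leading coefficient of $M(s,\pi)$ at $0$ is a nonzero scalar $M_0$. We find its argument as in \cite{Ols}. Take $v\neq0$ in $\pi$, and let $\varphi$ be the characteristic function of a small lattice in $A$. Let $f_s$ be the flat section supported in the big cell with $f_s\left(\begin{smallmatrix}1&0\\y&1\end{smallmatrix}\right)=\varphi(y)\,v\otimes v$. For invertible $x$,
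$$wu(x)=\begin{pmatrix}-x^{-1}&1\\0&x\end{pmatrix}\begin{pmatrix}1&0\\x^{-1}&1\end{pmatrix}.$$
Put $y=x^{-1}$, and let $(\cdot,\cdot)$ denote invariant inner products. We obtain
$$\big(M(s,\pi)f_s(1),v\otimes v\big)\sim\omega_\pi(-1)\int_G\varphi(y)\,\nu(y)^{2s}\,|(\pi(y)v,v)|^2dy.$$
For real $s>0$ the integral converges by square-integrability, and it is positive. Hence $M_0/|M_0|=\omega_\pi(-1)$. Comparing leading coefficients in \eqref{feq2} gives
$$\sg\alpha(s,\pi)=(-1)^{e(\pi,\mu)}\,c(\pi)\,\omega(-1)^n\omega_\pi(-1).$$

We turn to $\Gamma$. The representation $\phi_E\otimes\mu^{-1}$ is tempered and is conjugate to its dual, so its $\gamma$-factor at $\frac12$ equals $\epsilon_\mu(\phi)$. The representations $\Lambda=\wedge^2\phi\otimes\omega^{-1}$ and $\Sigma=\Sym^2\phi\otimes\omega^{-1}$ are tempered and self-dual, with sum $\phi\otimes\phi^\vee$. By \eqref{gammadual},
$$\gamma(2s+1,\Lambda,\psi)=\frac{\det\Lambda(-1)}{\gamma(-2s,\Lambda,\psi)},\qquad\det\Lambda(-1)=\omega_\pi(-1)^{N-1}\omega(-1)^n.$$
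At $s=0$, the function $\gamma(s,\Lambda,\psi)$ has a simple zero if $\kappa(\phi)=1$, and is finite and nonzero otherwise. Thus $\sg\gamma(-2s,\Lambda,\psi)=-\kappa(\phi)\sg\gamma(2s,\Lambda,\psi)$. Finally $L(s,\phi\otimes\phi^\vee)$ is positive for real $s>0$, so $\sg\gamma(2s,\phi\otimes\phi^\vee,\psi)=\omega_\pi(-1)^{N-1}$ by \eqref{BH}. Altogether,
$$\sg\Gamma(s,\phi)=-\kappa(\phi)\,\epsilon_\mu(\phi)\,\omega(-1)^n\omega_\pi(-1).$$
Since $N$ is even, Theorem \ref{factor} gives the result.
\end{proof}

\subsection{The sign of the bilinear form}

For $\omega=1$ in characteristic zero, the next result is due to Prasad and Ramakrishnan \cite{PR}. The last part of the proof uses their product formula.

\begin{prop}\label{sign}
One has $c(\pi)=\kappa(\phi)^m$.
\end{prop}
\begin{proof}
The statement involves only $\omega$. So we may apply Proposition \ref{parity} to $F\times F$ and to a character $(\chi,\omega\chi^{-1})$ as in Proposition \ref{pole}. By Lemma \ref{eps}, we obtain:
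\begin{equation}\label{split}
\text{if }c(\pi)\neq(-1)^{m+1}\kappa(\phi),\text{ then $m$ is even and $\pi$ has a Shalika functional.}
\end{equation}
This settles the case of odd $m$. Let $m$ be even; we must show that $c(\pi)=1$.

\smallskip
\emph{Generic representations of $GL(N,F)$.} Let $\pi_0\simeq\pi_0^*$ be unitary and generic, and put $\varepsilon=\diag(-1,1,\dots,-1,1)$. By \cite{Ber}, the form $B$ is given on the Whittaker model by
$$B(\varphi,\varphi')=\int\varphi(p)\varphi'(\varepsilon p)\tom(p)^{-1}dp,$$
where $p$ runs over the mirabolic subgroup modulo the upper unipotent matrices. The substitution $p\mapsto\varepsilon p$ shows that $c(\pi_0)=1$.

\smallskip
\emph{Characteristic zero.} We first show that $c(\pi)=1$ if $\pi$ has a Shalika functional $\ell$. Put $\varepsilon=\diag(I_{m/2},-I_{m/2})$ and
$$\mathcal B(v,v')=\int_{F^\times\backslash\mathcal S}B(\pi(h)v,\pi(\varepsilon)v')\,\Theta(h)^{-1}dh.$$
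This form is nonzero by Proposition \ref{BPW}. We have $\tom(\varepsilon)=\omega(-1)^n$, and $\tom(h)=\Theta(h)\Theta(\varepsilon h\varepsilon)$ on $\mathcal S$. So the substitution $h\mapsto\varepsilon h^{-1}\varepsilon$ gives $\mathcal B(v,v')=c(\pi)\mathcal B(v',v)$. Thus $\mathcal B$ is $(\mathcal S,\Theta)$-equivariant in each variable. By uniqueness it is a multiple of $\ell\otimes\ell$, and so $c(\pi)=1$.

Now suppose that $c(\pi)=-1$. If $\kappa(\phi)=-1$, then $\pi$ has a Shalika functional by \eqref{split}. If $\kappa(\phi)=1$, apply \eqref{split} to the transfer $\pi_0$ of $\pi$ to $GL(N,F)$, for which $c(\pi_0)=1$. Then $\pi_0$ has a Shalika functional, and so does $\pi$, by Proposition \ref{BPW}. In both cases we reach a contradiction.

\smallskip
\emph{Positive characteristic.} Write the invariant of $A$ as $-r/N$ with $1\leq r\leq N$. As $m$ is even, so is $r$. Write $\phi=\tau\otimes S_t$, where $\tau$ is an irreducible representation of the Weil group and $S_t$ is the irreducible $t$-dimensional representation of $SL(2,\C)$. Since $\tau\simeq\tau^\vee\otimes\omega$, the determinant of $\tau$ has finite order. So $\tau$ and $\omega$ factor through the group of a finite Galois extension $F'/F$.

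By Krasner's lemma and passage to a decomposition field, $F'/F$ is the completion at some place of a Galois extension of global fields with the same group. Pass to an extension $k$ of the base field, of degree $r+1$, in which that place splits completely. We obtain places $v_0,\dots,v_r$ of $k$ with completion $F$, and Galois representations $\boldsymbol\tau,\bom$ of $k$ with finite image. They restrict to $\tau,\omega$ at each $v_i$, and $\boldsymbol\tau\simeq\boldsymbol\tau^\vee\otimes\bom$.

Take an elliptic curve over $k$ with split multiplicative reduction at each $v_i$. Let $T$ be its first $\ell$-adic cohomology group with a half Tate twist, and identify $\overline{\mathbb Q}_\ell$ with $\C$. Then $T$ is self-dual, with trivial determinant and parameter $S_2$ at each $v_i$. So $\boldsymbol\tau\otimes\Sym^{t-1}T$ has parameter $\phi$ at each $v_i$, and in particular it is irreducible. By \cite{Laf} it corresponds to a cuspidal representation $\Pi_0$ with $\Pi_0\simeq\Pi_0^\vee\otimes\bom$.

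Let $\mathcal A$ be the division algebra with invariant $-r/N$ at $v_0$, invariant $1/N$ at $v_1,\dots,v_r$, and invariant $0$ elsewhere. Let $\Pi$ be the automorphic representation of $\mathcal A^\times$ with $\JL(\Pi)=\Pi_0$. By Proposition \ref{JL}, the space of $\Pi$ is stable under $\varphi\mapsto\bar\varphi\cdot(\bom\circ\mathrm{Nrd})$. So the symmetric form $\int\varphi\varphi'\,(\bom\circ\mathrm{Nrd})^{-1}$ on $\Pi$ is nonzero. It is the product of the local forms $B$, and $\prod_v\bom_v(-1)=1$. Therefore $\prod_vc(\Pi_v)=1$.

At the split places $\Pi_v$ is unitary and generic, so $c(\Pi_v)=1$. The signs at $v_1,\dots,v_r$ are equal, and $r$ is even. Hence $c(\pi)=c(\Pi_{v_0})=1$.
\end{proof}

\subsection{The distinction criterion}

From now on $E$ is a field.

\begin{thm}\label{discrete}
A discrete series $\pi$ of $GL(m,D)$ with parameter $\phi$ is distinguished if and only if $\phi$ is $\omega$-symplectic and $\epsilon_\mu(\phi)=(-1)^m$.
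\end{thm}
\begin{proof}
If $\pi$ is distinguished, its central character is unitary. Then $\pi$ is unitary, and $\pi\simeq\pi^*$ by Proposition \ref{gelfand}. If $\phi$ is $\omega$-symplectic, we also have $\pi\simeq\pi^*$. So we may assume that $\pi\simeq\pi^*$. Propositions \ref{parity} and \ref{sign} give
\begin{equation}\label{final}
(-1)^{e(\pi,\mu)}=(-\kappa(\phi))^{m+1}\epsilon_\mu(\phi).
\end{equation}
By Proposition \ref{pole}, $\pi$ is distinguished exactly when the left side is $-1$. This proves the theorem when $\kappa(\phi)=1$.

Suppose that $\kappa(\phi)=-1$. The right side of \eqref{final} is then $\epsilon_\mu(\phi)$, for every inner form. So $\pi$ is distinguished if and only if its transfer $\pi_1$ to a division algebra of degree $N$ is distinguished. But $c(\pi_1)=-1$ by Proposition \ref{sign}, so $\pi_1$ is not distinguished, by Proposition \ref{gelfand}.
\end{proof}

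\section{The conjecture of Prasad and Takloo-Bighash}

It remains to pass from discrete series to all irreducible representations. For $\mu=1$ this reduction is due to Suzuki \cite{Suz}; see also \cite{BM,XY}. The ordering of segments used below goes back to Gurevich \cite{Gur}.

\begin{lem}\label{symmetric}
The multiset of exponents of a distinguished irreducible representation, or of a distinguished product of discrete series, is symmetric about $0$.
\end{lem}
\begin{proof}
A distinguished representation of finite length has a distinguished irreducible subquotient, so we may assume irreducibility. A distinguished cuspidal representation has unitary central character, hence exponent $0$. A noncuspidal one is a quotient of some $\sigma_1\times\sigma_2$ with $\sigma_1,\sigma_2$ irreducible. By Proposition \ref{orbit}, some Jacquet module of $\sigma_1\otimes\sigma_2$ has an irreducible subquotient $\tau_1\otimes\tau\otimes\tau^*\otimes\tau_2$ with $\tau_1$ and $\tau_2$ distinguished, where some factors may be absent. We conclude by induction on $m$.
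\end{proof}

\begin{prop}\label{standard}
Let $\Delta_1,\dots,\Delta_t$ be discrete series with $b(\Delta_1)\geq\dots\geq b(\Delta_t)$, and suppose that $\Delta_1\times\dots\times\Delta_t$ is distinguished. Then the multiset $\{\Delta_i\}$ can be partitioned into pairs $\{\Delta,\Delta^*\}$ and distinguished singletons.
\end{prop}
\begin{proof}
We use induction on $t$, and may assume $t\geq2$. Put $b=b(\Delta_1)$. By Lemma \ref{symmetric}, all exponents of the $\Delta_i$ lie in $[-b,b]$. Apply Proposition \ref{orbit} to $\Delta_1\otimes(\Delta_2\times\dots\times\Delta_t)$, and the geometric lemma to the second factor. We obtain Jacquet modules $\Delta_i'\otimes\Delta_i''$ of the $\Delta_i$, in which either factor may be absent, such that:
\begin{itemize}
\item $\Delta_1'$ and $\Delta_2''\times\dots\times\Delta_t''$ are distinguished;
\item $(\Delta_1'')^*$ is a quotient of $\Delta_2'\times\dots\times\Delta_t'$.
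\end{itemize}

Suppose that $\Delta_1'$ is present. Its largest exponent is $b$, so its smallest is $-b$. The exponents of $\Delta_1''$ would be smaller than $-b$, so $\Delta_1''$ is absent. Then $\Delta_1$ and $\Delta_2\times\dots\times\Delta_t$ are distinguished, and induction applies.

Otherwise $\Delta_1^*$ is a quotient of $\Delta_2'\times\dots\times\Delta_t'$. The factors which are present satisfy $b(\Delta_i')=b(\Delta_i)$, so they are ordered as in part 3 of Proposition \ref{reps}. By the uniqueness stated there, only one of them is present, say $\Delta_j'$, and $\Delta_j'=\Delta_1^*$. Its smallest exponent is $-b$, so $\Delta_j''$ is absent and $\Delta_j=\Delta_1^*$. The product of the remaining $\Delta_i$ is distinguished, and induction applies again.
\end{proof}

\begin{proof}[Proof of Theorem A]
For discrete series, the conjecture follows from Theorem \ref{discrete} and Lemma \ref{eps}. Let $\pi$ be any distinguished irreducible representation. It is a quotient of a product $\Delta_1\times\dots\times\Delta_t$ as in Proposition \ref{standard}, where $\Delta_i$ is a representation of $GL(m_i,D)$.

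A pair $\{\Delta,\Delta^*\}$ contributes to $\phi$ the $\omega$-symplectic summand $\phi_\Delta\oplus\phi_\Delta^*$, for which $\epsilon_\mu=1$ by Lemma \ref{eps}. It contributes an even integer to $m$. By Theorem \ref{discrete}, a distinguished singleton $\Delta_i$ contributes an $\omega$-symplectic summand with $\epsilon_\mu=(-1)^{m_i}$. Hence $\phi$ is $\omega$-symplectic and $\epsilon_\mu(\phi)=(-1)^m$. By Lemma \ref{eps}, these are conditions 1 and 2.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $\pi$ be distinguished. By Theorem A we have $\phi\simeq\phi^*$, hence $\pi\simeq\pi^*$. Proposition \ref{gelfand} then gives multiplicity one. An irreducible $\omega$-symplectic $\phi'$ occurs an even number of times in the pairs of Proposition \ref{standard}. If its multiplicity in $\phi$ is odd, it is therefore the parameter of a distinguished discrete series of $GL(2n'/d,D)$. Theorem \ref{discrete} and Lemma \ref{eps} give the stated value of its $\epsilon$-factor.

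Conversely, let $\pi=\Delta_1\times\dots\times\Delta_t$ be irreducible and satisfy the conditions. As $\phi$ is $\omega$-symplectic, each irreducible $\phi'$ has the same multiplicity as $\phi'^*$, and the $\omega$-orthogonal ones have even multiplicity. So the $\Delta_i$ can be grouped into pairs $\{\Delta,\Delta^*\}$, together with one singleton for each $\omega$-symplectic $\phi'$ of odd multiplicity.

These singletons are distinguished by Theorem \ref{discrete}. Each $\Delta\times\Delta^*$ is distinguished, by the leading coefficient of $J(s,\Delta)$ at $s=0$. Since $\pi$ is irreducible, its factors may be reordered. Corollary \ref{closed} now shows that $\pi$ is distinguished.
\end{proof}

\end{document}
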